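\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[body={15cm,22cm}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gap}{\operatorname{gap}}
\begin{document}

\title{Path-dependent PDE, Optimal Stopping and the Cost of the Nonlinear Feynman-Kac Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the cost of solving a semilinear path-dependent PDE, with or without an obstacle, by a Monte-Carlo method. For Lipschitz data, the logarithm of the least cost of reaching accuracy $\eps$ is of exact order $\log^2(1/\eps)/\log\log(1/\eps)$. In particular no method of polynomial cost exists, even in dimension one and for the generator $|z|$. The obstacle is not the cause of this. We prove that every optimal stopping problem with $n$ dates and payoff in $[0,1]$ can be solved with $O(n^2\eps^{-c})$ simulation steps, where $c$ is an absolute constant, whatever the dimension and the dependence on the path.
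\end{abstract}

\section{Introduction}

Nonlinear backward stochastic differential equations (BSDEs) were first solved by Pardoux and Peng \cite[1990]{PP1}. Peng \cite[1991]{Peng} and Pardoux and Peng \cite[1992]{PP2} showed that Markovian BSDEs represent the solutions of semilinear parabolic PDEs. El Karoui et al.\ \cite[1997]{EKPPQ} extended this nonlinear Feynman-Kac formula to obstacle problems. Using the derivatives $D_t,D_x$ of Dupire \cite[2009]{Dupire}, Peng and Wang \cite[2011]{PW} freed the formula from the Markov assumption.

To describe the present form of the formula, let $B$ be a $d$-dimensional Brownian motion, write $B_t$ for its path on $[0,t]$, and consider
\begin{equation}\tag{BSDE}
\begin{array}{l}
-dY(t)=f(B_t,Y(t),Z(t))dt+dA(t)-Z(t)dB(t),\quad Y(1)=\Phi(B_1),\\[2pt]
Y(t)\ge g(B_t),\quad (Y(t)-g(B_t))dA(t)=0,
\end{array}
\end{equation}
where $A$ is continuous and nondecreasing. Then $Y(t)=u(B_t)$, and the function $u$ of the path solves
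\begin{equation}\tag{PDE}
\max\big\{D_tu+\tfrac12\operatorname{tr}D_{xx}u+f(\gamma_t,u,D_xu),\ g-u\big\}=0,\qquad u(\gamma_1)=\Phi(\gamma_1).
\end{equation}
The solution is classical when the data are smooth and there is no obstacle \cite{PW}. For viscosity solutions see \cite{EKTZ,Ekren}.

A principal use of such a formula, recalled in \cite{PW}, is to solve the PDE by simulation. This matters most on the path space, where a mesh of accuracy $\eps$ has a number of points exponential in a power of $1/\eps$. If $f=0$ and there is no obstacle, the ordinary Monte-Carlo method has a cost polynomial in $1/\eps$. The question is whether this survives the nonlinearity.

For Markovian equations without obstacle it does. The multilevel Picard method has a cost polynomial in $d$ and $1/\eps$ \cite{HJKNW}, also when $f$ depends on the gradient \cite{HJK}. Path-dependent equations can be discretized in time \cite{Zhang,BLT}, but the number of variables then grows with the number of dates. See \cite{BL} for a method based on Wiener chaos.

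With an obstacle the question arises already for $f=0$, which is the problem of optimal stopping, or of pricing an American option. Suppose there are $n$ dates. The random tree of Broadie and Glasserman \cite{BG} and the multilevel estimator of \cite{ZWBG} have a cost exponential in $n$. Chen and Goldberg \cite{CG} obtained a cost of the form $\exp(O(\eps^{-2}))\,n^{O(1/\eps)}$, which is polynomial in $n$ for fixed $\eps$. We know of no earlier bound, for general payoffs, that is polynomial in $n$ and $1/\eps$ together.

In this paper we answer the question in both cases, and the answers are opposite.
\begin{itemize}
\item Optimal stopping has polynomial cost. For an arbitrary process that can be simulated and an arbitrary payoff in $[0,1]$, the value can be computed with $O(n^2\eps^{-c})$ simulation steps, where $c$ is an absolute constant (Theorem \ref{stop}).
\item The equation of Peng and Wang, with Lipschitz data, does not. The least cost $N(\eps)$ of solving (PDE) satisfies
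\[
\log N(\eps)\asymp\frac{\log^2(1/\eps)}{\log\log(1/\eps)},
\]
with or without an obstacle (Theorem \ref{main}). The lower bound holds for every randomized algorithm, already for $d=1$ and $f=|z|$.
\end{itemize}
Thus dependence on the path is a difficulty of a different kind from high dimension.

Our stopping algorithm alternately shortens the horizon and reduces the size of the payoff. The second operation subtracts a martingale, an idea that underlies the dual methods of \cite{Rogers,HK} and is iterated in \cite{CG}. The first uses the last time at which the payoff reaches a level, and is reminiscent of the representation by running suprema in \cite{BEK}. The costs are balanced as in multilevel methods \cite{Giles,HJKNW}. For the lower bound we use two known devices: laws that have the same moments but different absolute means \cite{LNS}, and laws that agree on every small set of coordinates \cite{BIVW}.

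Section 2 contains notation and known results. Section 3 treats optimal stopping. In Section 4 we construct two families of terminal values that are hard to tell apart. The results on (PDE) are proved in Section 5.

The constant $c$ given by our proof is very large. Theorem \ref{stop} settles what is possible, but its algorithm is not meant for practical use.

\section{Preliminaries}

\subsection{Backward stochastic differential equations}

Let $\Lambda_t$ be the set of c\`adl\`ag paths $\gamma_t:[0,t]\to\mathbb R^d$, and let $\Lambda=\bigcup_{t\le1}\Lambda_t$, with the distance
\[
d_\infty(\gamma_t,\bar\gamma_s)=\sup_{r\le1}|\gamma_t(r\wedge t)-\bar\gamma_s(r\wedge s)|+|t-s|.
\]
We fix $L\ge1$ and make the following assumptions.

\smallskip
(\textbf{H1}): $\Phi:\Lambda_1\to[-L,L]$ is $L$-Lipschitz.

(\textbf{H2}): $f:\Lambda\times\mathbb R\times\mathbb R^d\to\mathbb R$ is $L$-Lipschitz in each argument, and $|f(\cdot,0,0)|\le L$.

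(\textbf{H3}): Either $g\equiv-\infty$ and $A\equiv0$, or $g:\Lambda\to[-L,L]$ is $L$-Lipschitz and $g\le\Phi$ on $\Lambda_1$.
\smallskip

Then (BSDE) has a unique square integrable solution \cite{PP1,EKPPQ}. We study the computation of $u(0):=Y(0)$. The value of $u$ at another point is a problem of the same kind, with shifted data.

Let $\tau\le1$ be a stopping time and $\xi$ a bounded $\mathcal F_\tau$-measurable variable. We denote by $\cE^f_\tau[\xi]$ the initial value of the BSDE without obstacle that has terminal value $\xi$ and generator $f1_{[0,\tau]}$. The next lemma is standard; see \cite{EPQ} for (a) and (c), and \cite{QS} for (b).

\begin{lemma}\label{known}
(a) $\cE^f_\tau[\xi]$ is nondecreasing in $\xi$. Let $f,f'$ be adapted generators, $L$-Lipschitz in $(y,z)$ and bounded by $L$ at $(y,z)=(0,0)$. If $|\xi|\le L$ and $\tau\le\tau'\le\tau+H$, then
\[
|\cE^f_\tau[\xi]-\cE^{f'}_{\tau'}[\xi']|^2\le C_L\big(E|\xi-\xi'|^2+E\sup_{t,y,z}|f-f'|^2+H\big).
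\]
(b) $u(0)=\sup_\tau\cE^f_\tau[g(B_\tau)1_{\{\tau<1\}}+\Phi(B_1)1_{\{\tau=1\}}]$, where only $\tau=1$ is allowed if $g\equiv-\infty$.

\noindent(c) If $f=|z|$, then $\cE^f_1[\xi]=\sup_\theta E^\theta[\xi]$. Here $\theta$ runs over the adapted processes with $|\theta|\le1$, and under $P^\theta$ the process $B$ is a Brownian motion with drift $\theta$.
\end{lemma}

We also use the regularity theorem of Zhang (\cite{Zhang}, \cite[Chapter 5]{Book}).

\begin{lemma}\label{zhang}
Let $(Y,Z)$ solve a BSDE on $[0,H]$, $H\le1$, with a Lipschitz generator $f(y,z)$ and terminal value $\varphi(B(H))$, where $\varphi$ is bounded and Lipschitz. Divide $[0,H]$ into intervals $[t_i,t_{i+1}]$ of length $h$, and put $\bar Z_i=h^{-1}E[\int_{t_i}^{t_{i+1}}Z(s)ds\,|\,\mathcal F_{t_i}]$. Then
\[
|Y|+|Z|\le C,\qquad\sum_iE\int_{t_i}^{t_{i+1}}|Z(s)-\bar Z_i|^2ds\le Ch,
\]
where $C$ depends only on $d$, $|f(0,0)|$, $\sup|\varphi|$ and the Lipschitz constants.
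\end{lemma}

\subsection{Monte-Carlo algorithms}

An algorithm works with real numbers. It pays one unit for an elementary operation, for a uniform or Gaussian random number, and for an evaluation of $\Phi$, $f$ or $g$ at a point of its choice. It knows $d$ and $L$, and learns about the data only through these evaluations, which may be chosen adaptively.

\begin{definition}
$N(\eps)$ is the least worst-case cost of an algorithm which, for all data satisfying (\textbf{H1})--(\textbf{H3}), returns a number within $\eps$ of $u(0)$ with probability at least $3/4$.
\end{definition}

The median of $O(\ell)$ independent outputs fails with probability at most $e^{-\ell}$, so the number $3/4$ plays no role.

\begin{definition}
A \emph{stopping problem} $\cP$ of horizon $n$ and range $\rho$ consists of a Markov chain $(X_t)_{t=0}^n$ on a measurable space, whose state includes the date, and a payoff $G_t=G(X_t)\in[0,\rho]$. Its value is $\val(\cP)=\sup_\tau EG_\tau$. A \emph{majorant} is a bounded supermartingale $U_t=U(X_t)$ with $U\ge G$, and $\gap(U)=EU_0-\val(\cP)$. The smallest majorant is the Snell envelope $V_t=V(X_t)$.
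\end{definition}

The state may contain the whole past, so the Markov property is no restriction. The initial state may be random. A \emph{step} draws the next state from a state that was given or produced before, and displays its payoff. A \emph{run} is a simulation up to the horizon, from such a state or from the start.

To \emph{mark} a chain is to draw at each date, with fresh random numbers, a variable whose law depends on the present state and on the marks already drawn. The state together with its marks is again a Markov chain. The marks do not affect the transitions of $X$. Hence they change neither conditional expectations of functionals of $X$, nor majorants, nor Snell envelopes. We write $E_t$ and $P_t$ for conditioning on the states and marks up to and including date $t$.

An \emph{estimate with tolerance $\eta$} of a number $q$ is a random variable that lies in $[q-\eta,q+\eta]$ with probability at least $1-e^{-\ell}$, where $\ell\ge1$ is a parameter. By Hoeffding's inequality, the mean of a $[0,1]$-valued variable can be estimated from $\lceil\ell\eta^{-2}\rceil$ samples. Adding $\eta/2$ to an estimate with tolerance $\eta/2$ gives an estimate in $[q,q+\eta]$.

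\begin{remark}\label{ideal}
In Section 3 we analyze an \emph{ideal} algorithm, in which each estimate that misses its prescribed interval is replaced by the nearest point of that interval. All chains, and all numbers to be estimated, are defined in terms of the ideal algorithm. Thus its estimates are always correct, and each of them needs a replacement with conditional probability at most $e^{-\ell}$. The real algorithm, run on the same random numbers, performs the same computation unless some replacement occurs. Our sample sizes and horizons are deterministic, so the same cost bound holds for both.
\end{remark}

\section{Computation of the Snell envelope}

\begin{theorem}\label{stop}
There are absolute constants $C,c$ and an algorithm with the following property. For every stopping problem of horizon $n\ge1$ and range $1$, every state $x$ and every $\eps\in(0,1)$, it returns a number within $\eps$ of $V(x)$ with probability at least $3/4$. It uses at most $Cn^2\eps^{-c}$ steps and other operations.
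\end{theorem}

\begin{corollary}
A randomized stopping rule with expected payoff at least $\val(\cP)-3\eps$ can be executed at a cost polynomial in $n$ and $1/\eps$.
\end{corollary}

\begin{proof}
Estimate $V_t$ at each date with tolerance $\eps$ and failure probability $\eps/(n+1)$. Stop as soon as the estimate is at most $G_t+\eps$. The ideal rule stops no later than the first date with $V=G$, up to which $V$ is a martingale. When it stops, $V-G\le2\eps$. The real rule differs from it with probability at most $\eps$.
\end{proof}

The proof of the theorem rests on two reductions.

\subsection{Reduction of the horizon}

Consider a problem of range $1$ and a number $\eta\in(0,1]$. Let $\bar G=\eta\lfloor G/\eta\rfloor$, and let $\bar V$ be its Snell envelope, so that $0\le V-\bar V\le\eta$. For $t<n$ put
\[
p_t=P_t(\bar G_s<\bar G_t\text{ for all }s>t).
\]
Note that $p_t=0$ if $\bar G_t=0$.

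\begin{lemma}\label{record}
For $t<n$ we have $\bar V_t-E_t\bar V_{t+1}\le p_t$ and $E_t\sum_{s=t}^{n-1}p_s\le1/\eta$.
\end{lemma}

\begin{proof}
Stop at the first $s>t$ with $\bar G_s\ge\bar G_t$, or at $n$ if there is none. This rule shows that $E_t\bar V_{t+1}\ge(1-p_t)\bar G_t\ge\bar G_t-p_t$. The first claim follows, since $\bar V_t=\max(\bar G_t,E_t\bar V_{t+1})$. Next, at the dates $s<n$ where $\bar G_s$ exceeds all later values, $\bar G$ takes distinct positive multiples of $\eta$. So there are at most $1/\eta$ such dates.
\end{proof}

\begin{proposition}\label{thin}
Let $\cP$ have horizon $n\ge1$ and range $\rho$, and let $K\ge1$ be an integer. By observing a marked chain at a nondecreasing sequence of stopping times, with the same payoff, one obtains a problem $\cP'$ of horizon $K^3$ such that
\[
0\le\val(\cP)-\val(\cP')\le3\rho/K.
\]
A majorant $U$ of $\cP$, observed at these times, is a majorant $U'$ of $\cP'$, and $EU'_0\le EU_0$. A run of $\cP'$ takes at most $nK+1$ runs of $\cP$ and $O(n^2K+K^3)$ operations.
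\end{proposition}

\begin{proof}
We may take $\rho=1$. Let $\eta=1/K$. At each date $t<n$, make $K$ independent runs from $X_t$. \emph{Select} $t$ if in at least one of them all later values of $\bar G$ are smaller than $\bar G_t$. The conditional probability of this is $1-(1-p_t)^K\le Kp_t$. The date $n$ is always selected. The new chain consists of the states at the first $K^3+1$ selected dates, the state at date $n$ being repeated if necessary. Only the upper bound on $\val(\cP)-\val(\cP')$ needs proof.

Consider the rule that stops at the first selected date with $\bar G=\bar V$. Start it at date $t$, and let $\lambda_t$ be $\bar V_t$ minus the expected value of $\bar G$ that it collects, given $X_t$ but not the mark at $t$. We claim that $\lambda_t\le1/K$. This is clear for $t=n$; assume it for $t+1$. If $\bar G_t<\bar V_t$, then $\lambda_t=E[\lambda_{t+1}|X_t]\le1/K$. Otherwise Lemma \ref{record} gives
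\[
\lambda_t\le(1-p_t)^K(p_t+1/K)\le e^{-Kp_t}(1+Kp_t)/K\le1/K.
\]
So the rule loses at most $2/K$, rounding included. The expected number of selected dates before $n$ is at most $K^2$, again by Lemma \ref{record}. Hence this number exceeds $K^3$ with probability at most $1/K$. Outside this event the rule stops at a date of the new chain.
\end{proof}

\subsection{Reduction of the payoff}

The second reduction uses rough knowledge of a majorant. Its essential feature is that the value can be preserved with an error far smaller than the error in this knowledge.

\begin{proposition}\label{shrink}
Let $\cP$ have horizon $n\ge1$, range $1$ and a majorant $U$. Let $0<\eta\le10^{-3}$, $\delta=\eta^3$ and $0<\theta\le1$. Suppose that $U-G$ can be estimated with tolerance $\delta$ at each state where $G>0$. Then on a marked chain there is a problem $\cP'$ of horizon $n$ and range $2\sqrt\eta$, with payoff $G'$ and a majorant $U'$, and there is a number $\mu$, such that:
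\begin{itemize}
\item[(i)] $0\le\val(\cP)-\mu-\val(\cP')\le\gap(U)/\delta+\theta+e^{1-1/(2\sqrt\eta)}$;
\item[(ii)] $EU_0'\le EU_0-\mu$;
\item[(iii)] if $G'_t>0$, then $G_t>0$ and $0\le(U'_t-G'_t)-(U_t-G_t)\le\theta$.
\end{itemize}
A run of $\cP'$, or an estimate of $\mu$ with tolerance $\theta$, takes a number of runs of $\cP$, of estimates and of operations that is bounded by a fixed polynomial in $n,1/\eta,1/\theta,\ell$.
\end{proposition}

\begin{proof}
We mark the chain four times. The aim of the first three markings is a stopping time $\zeta$ that is nearly optimal and yet almost never too early.

\smallskip\emph{Step 1: flattening.}
At each date with $G_t>0$, estimate $U_t-G_t$ with tolerance $\delta$. Put $G^*_t=G_t$ if the estimate is at most $2\delta$, and $G_t^*=0$ in all other cases. Let $W\le U$ be the Snell envelope of $G^*$. Then
\begin{equation}\label{flat}
0\le W_t-G^*_t\le3\delta\qquad\text{if }G^*_t>0\text{ or }t=n.
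\end{equation}
If $\tau_0$ is optimal for $\cP$, then $E(U_{\tau_0}-G_{\tau_0})\le\gap(U)$. Also $G^*_t\ne G_t$ implies $U_t-G_t>\delta$. By Markov's inequality,
\begin{equation}\label{loss1}
0\le\val(\cP)-EW_0\le\gap(U)/\delta.
\end{equation}

\emph{Step 2: check dates.}
Define $p_t$ as in Section 3.1, for the payoff $G^*$ and the number $\eta$. For $t<n$, draw an estimate $\hat p_t\in[p_t,p_t+1/n]$ if $G^*_t>0$, and put $\hat p_t=0$ otherwise. Let $\sigma_0=-1$. Let $\sigma_{j+1}$ be the first date $t\in(\sigma_j,n)$ with $\sum_{\sigma_j<s\le t}\hat p_s>\eta$, or $n$ if there is none. We call $\sigma_1,\sigma_2,\dots$ the check dates. Inequality (\ref{flat}) holds at each of them.

Let $\sigma(t)$ be the first check date in $[t,n]$. We have $\sum_{t\le s<\sigma(t)}p_s\le\eta$. By Lemma \ref{record}, the Snell envelope of the rounded payoff falls by at most $\eta$ in conditional mean between $t$ and $\sigma(t)$. Rounding costs another $\eta$, so
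\begin{equation}\label{between}
W_t-E_tW_{\sigma(t)}\le2\eta.
\end{equation}
The same lemma gives
\begin{equation}\label{count}
E_t\#\{j:t\le\sigma_j<n\}\le1+\eta^{-1}(\eta^{-1}+1)\le3\eta^{-2}.
\end{equation}

\emph{Step 3: the time $\zeta$.}
For $j\ge1$ with $\sigma_j<n$, let $a_j=W_{\sigma_j}-E_{\sigma_j}W_{\sigma_{j+1}}\ge0$. By (\ref{flat}), $a_j$ is within $3\delta$ of $G^*_{\sigma_j}-E_{\sigma_j}G^*_{\sigma_{j+1}}$. At date $\sigma_j$, estimate this last number with tolerance $\delta$, subtract $4\delta$, and take the positive part. The result $\hat a_j\ge0$ satisfies $a_j-8\delta\le\hat a_j\le a_j$. Let $\zeta$ be the first check date $\sigma_j<n$ with $\sum_{i\le j}\hat a_i>\sqrt\eta$, or $n$ if there is none. Put
\[
J_t=E_tG^*_\zeta,\qquad\mu=EG^*_\zeta.
\]
For $t\le\zeta$ we have $\sigma(t)\le\zeta$. By (\ref{flat}), (\ref{between}) and (\ref{count}),
\begin{equation}\label{near}
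0\le W_t-J_t\le2\eta+E_t\sum_{i:\,t\le\sigma_i<\zeta}a_i+3\delta
\le2\eta+\sqrt\eta+24\delta\eta^{-2}+3\delta\le2\sqrt\eta.
\end{equation}

Now let $\tau$ be the first date with $W=G^*$. It is optimal for $G^*$, and $W$ is a martingale up to $\tau$. We claim that
\begin{equation}\label{late}
P(\zeta<\tau)\le e^{1-1/(2\sqrt\eta)}.
\end{equation}
Put $q_j=P_{\sigma_j}(\tau\le\sigma_{j+1})$. On $\{\sigma_j<\tau\}$, inequality (\ref{between}) applied at time $\tau$ gives
\[
a_j=E_{\sigma_j}\big[(W_\tau-W_{\sigma_{j+1}})1_{\{\tau\le\sigma_{j+1}\}}\big]\le2\eta q_j.
\]
Since $(1-q)e^q\le1$, the sequence $1_{\{\sigma_j<\tau\}}\exp(\sum_{1\le i<j}q_i)$, $j\ge1$, is a nonnegative supermartingale with first term at most $1$. If $\zeta=\sigma_j<\tau$, then $\sum_{i\le j}q_i>1/(2\sqrt\eta)$, so its $j$-th term exceeds $e^{1/(2\sqrt\eta)-1}$. The maximal inequality proves (\ref{late}).

\smallskip\emph{Step 4: the new payoff.}
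At each date $t<\zeta$, draw an estimate $\hat J_t\in[J_t,J_t+\theta]$. Define
\[
G'_t=(G^*_t-\hat J_t)^+1_{\{t<\zeta\}},\qquad U'_t=(U_t-J_t)1_{\{t<\zeta\}}.
\]
By (\ref{near}), $G'\le2\sqrt\eta$. The process $U-J$, stopped at $\zeta$, is a nonnegative supermartingale. Hence $U'$ is a majorant of $G'$, and (ii) holds. The same argument with $W$ in place of $U$ gives $\val(\cP')\le EW_0-\mu$. On the other hand,
\[
\val(\cP')\ge EG'_{\tau\wedge\zeta}\ge E[G^*_{\tau\wedge\zeta}-J_{\tau\wedge\zeta}]-\theta\ge EW_0-P(\zeta<\tau)-\mu-\theta.
\]
With (\ref{loss1}) and (\ref{late}), this proves (i). If $G'_t>0$, then $t<\zeta$ and $G^*_t=G_t>0$. Thus $U'_t-G'_t=U_t-G_t+\hat J_t-J_t$, which is (iii).

Finally, each of Steps 2--4 makes at most $n$ estimates per run. Each of these is the average of a bounded variable over polynomially many runs of the chain of the preceding step. The same is true of the estimate of $\mu$. There are only three such levels, so the cost is as stated.
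\end{proof}

\subsection{Proof of Theorem \ref{stop}}

We start the chain at $x$, call this problem $\cP$, and write $\Delta=V-G$ for its slack function. For $\eps\ge1/2$ we return $1/2$. For $\eps<1/2$ we define the algorithm recursively. It will call itself only with accuracies at least $2\eps$, and always on the \emph{original} chain.

Let $R$ be a large integer, fixed below independently of the problem and of $\eps$. Put $r_0=1/\eps$ and $r_{i+1}=r_i^{9/10}$, and let $I$ be the first index with $r_I<R$. For large $R$ we have $r_i\ge2r_{i+1}$ when $i<I$, and hence
\begin{equation}\label{sums}
\sum_{i<I}r_i^{-s}\le2R^{-s}\quad(s\ge1).
\end{equation}

\emph{Step 1: the chain of problems.}
We construct problems $\cP_0,\dots,\cP_I$, with payoffs $G^i$ and majorants $U^i$, such that:
\begin{itemize}
\item[(a)] $\cP_i$ has range $\eps r_i$ and horizon at most $r_i^{40}$;
\item[(b)] $\gap(U^i)\le\eps r_i^{-10}$;
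\item[(c)] each state of $\cP_i$ contains a state $x'$ of $\cP$, and $|U^i-G^i-\Delta(x')|\le\eps r_i^{-10}$ wherever $G^i>0$.
\end{itemize}
For $\cP_0$, apply Proposition \ref{thin} to $\cP$ and $V$, with $K=\lceil3r_0^{11}\rceil$. Then (a)--(c) hold, and $0\le\val(\cP)-\val(\cP_0)\le\eps r_0^{-10}$.

Let $i<I$ and write $r=r_i$. All estimates in the passage from $\cP_i$ to $\cP_{i+1}$ use $\ell=r^{42}$; we call them the estimates of stage $i$. Take the median of $O(\ell)$ recursive calls at $x'$ with accuracy $\eps r^{1/5}$. By (c), this gives an estimate of $U^i-G^i$ with tolerance $\eps r^{1/4}$. Divide the payoff by $\eps r$, apply Proposition \ref{shrink} with
\[
\eta=r^{-1/4},\qquad\delta=r^{-3/4},\qquad\theta=r^{-11},
\]
and return to the original units. The new range is $2\eps r^{7/8}\le\eps r_{i+1}$. Then apply Proposition \ref{thin} with $K=\lceil r^{11}\rceil$. The result is $\cP_{i+1}$. Its horizon is at most $8r^{33}\le r_{i+1}^{40}$, so (a) holds.

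We also obtain a number $\mu_i$, which we estimate with tolerance $\eps r^{-10}$. For large $R$,
\begin{equation}\label{lossi}
0\le\val(\cP_i)-\mu_i-\val(\cP_{i+1})\le\eps\big(r^{-10+3/4}+4r^{-10}+re^{1-r^{1/8}/2}\big)\le\tfrac12\eps r^{-9}.
\end{equation}
We have $EU_0^{i+1}\le EU_0^i-\mu_i$, so the gap grows by at most $\frac12\eps r^{-9}$. By Proposition \ref{shrink}(iii), the error in (c) grows by at most $\eps r^{-10}$. Since $r_{i+1}^{-10}=r^{-9}$, both (b) and (c) hold for $i+1$.

\smallskip\emph{Step 2: the output.}
The problem $\cP_I$ has horizon at most $R^{40}$ and range at most $\eps R$. We solve it by a random tree. Draw $M=R^{83}$ initial states, and $M$ successors of every state drawn. Run the backward recursion with empirical averages in place of expectations, and average over the initial states. Each level of the tree adds at most $\eps R/\sqrt M$ to the $L^2$ error, so the total $L^2$ error is at most $2\eps/\sqrt R$. For large $R$, the error exceeds $\eps/2$ with probability at most $1/8$, and the tree has at most $Q:=\exp(R^{41})$ vertices.

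We return the sum of this result and of the estimates of $\mu_0,\dots,\mu_{I-1}$. By (\ref{sums}) and (\ref{lossi}), the ideal algorithm has error at most $\eps$ with probability at least $7/8$.

\smallskip\emph{Step 3: the real algorithm and its cost.}
By the two propositions, there is an absolute constant $a$, independent of $R$, with the following property. A run of $\cP_{i+1}$, or the estimate of $\mu_i$, takes at most $r_i^a$ runs of $\cP_i$, and apart from these at most $r_i^a$ estimates, recursive calls and operations. Let $Q_i$ bound the total number of runs of $\cP_i$. We can take $Q_I=Q$ and $Q_i=2r_i^aQ_{i+1}$. Since $\prod_{j\ge i}r_j\le r_i^{10}$,
\begin{equation}\label{runs}
Q_i\le Qr_i^b,\qquad b=10(a+1).
\end{equation}
The number $Q_i$ also bounds the total number of estimates, recursive calls and operations of stage $i$. Hence the probability of any replacement, in the sense of Remark \ref{ideal}, is at most $\sum_{i<I}\exp(R^{41})r_i^b\exp(-r_i^{42})$. We now fix $R$ so large that this is at most $1/8$. Then the real algorithm succeeds with probability at least $3/4$.

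Let $C(\eps)$ be its worst-case cost for horizons at most $n$. A run of $\cP_0$ costs $O(n^2\eps^{-33})$. By (\ref{runs}),
\[
C(\eps)\le C_1n^2\eps^{-b-33}+Q\sum_{i<I}r_i^b\,C(\eps r_i^{1/5}),
\]
with an absolute constant $C_1$. Choose $c\ge5b+33$ such that $2QR^{b-c/5}\le1/2$. Then (\ref{sums}) and induction on $\lfloor\log_2(1/\eps)\rfloor$ give $C(\eps)\le2C_1n^2\eps^{-c}$, provided $C_1$ also bounds the cost for $\eps\ge1/2$. This proves the theorem.\ \rule{0.5em}{0.5em}

\section{Terminal values that are hard to distinguish}

We identify $\{-1,1\}^l$ with the leaves of a binary tree of depth $l$, and write $w\pm$ for the children of a vertex $w$. Let $0<\kappa\le1/5$. Given $\phi$ on the leaves, define $v=\phi$ on the leaves and
\begin{equation}\label{rec}
v(w)=\frac{v(w+)+v(w-)}2+\kappa\frac{|v(w+)-v(w-)|}2
\end{equation}
elsewhere. Let $\cE[\phi]$ be the value of $v$ at the root. This is the discrete form of the BSDE with generator $|z|$. The map $\cE$ is $1$-Lipschitz for the supremum norm, and $\cE[a+b\phi]=a+b\cE[\phi]$ for $b\ge0$.

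\begin{proposition}\label{hard}
Let $k$ be a sufficiently large integer, $D=k^k$, $n=2kD^2$ and $\frac12n^{-1/2}\le\kappa\le n^{-1/2}$. There are two laws $\mathbb P_\pm$ on functions $\psi:\{-1,1\}^n\to\{-1,1\}$, and two numbers $y^\pm$ with $y^+-y^-\ge2/D$, such that:
\begin{itemize}
\item[(i)] $\mathbb P_\pm(|\cE[\psi]-y^\pm|\le1/n)\ge9/10$;
\item[(ii)] the restriction of $\psi$ to any set of fewer than $D^k$ points has the same law under $\mathbb P_+$ and $\mathbb P_-$.
\end{itemize}
\end{proposition}

We prepare the proof with three lemmas. In this section $C$ and $c$ are positive absolute constants.

\begin{lemma}\label{angles}
There are probability measures $\nu_\pm$ on the circle that agree on trigonometric polynomials of degree at most $D$ and satisfy
\[
\int\cos\alpha\,d\nu_\pm=\lambda:=\cos\frac\pi D,\qquad
\int(1-\cos\alpha)^2d\nu_\pm\le\frac C{D^3},\qquad
\int|\sin\alpha|\,d(\nu_+-\nu_-)\ge\frac1{9\pi D}.
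\]
\end{lemma}

\begin{proof}
Let $c_j=\sqrt{2/D}\sin(\pi j/D)$ for $0\le j\le D$, and $c_j=0$ otherwise. Consider the Fej\'er-Korovkin kernel $F(\alpha)=|\sum_jc_je^{ij\alpha}|^2$. Its Fourier coefficients $\hat F(l)=\sum_jc_jc_{j+l}$ are nonnegative and vanish for $|l|>D-2$. Also $\hat F(0)=1$ and $\hat F(1)=\lambda$. Define
\[
d\nu_\pm=F(\alpha)(1\mp\cos2D\alpha)\,d\alpha/2\pi.
\]
All frequencies of $F(\alpha)\cos2D\alpha$ exceed $D$ in modulus. So both measures agree with $F\,d\alpha/2\pi$ up to degree $D$.

By Parseval's identity, the second integral equals $\frac14\sum_j(c_{j+1}-2c_j+c_{j-1})^2$. The second differences are $O(D^{-2}c_j)$ for $0<j<D$, and $O(D^{-3/2})$ for $j=0,D$. This gives the second claim.

The $l$-th Fourier coefficient of $|\sin\alpha|$ is $-2/(\pi(l^2-1))$ for even $l$, and $0$ for odd $l$. Moreover $\sum_{l\text{ even}}\hat F(l)\ge F(0)/2=D^{-1}\cot^2(\pi/2D)\ge D/4$. Hence
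\[
\int|\sin\alpha|\,d(\nu_+-\nu_-)=\sum_{l\text{ even}}\frac{4\hat F(l)}{\pi((2D+l)^2-1)}\ge\frac1{9\pi D}.
\]
\end{proof}

Let $M_w$ be the average of $\phi$ over the leaves below $w$, and let $\Delta_w=(M_{w+}-M_{w-})/2$. Let $S(\phi)$ be the average, over all paths from the root to a leaf, of the sum of $|\Delta_w|$ along the path.

\begin{lemma}\label{expand}
If $|\phi|\le1$ on a tree of depth $l$ and $\kappa^2l\le1/4$, then $|\cE[\phi]-M_{\rm root}-\kappa S(\phi)|\le2\kappa^2l$.
\end{lemma}

\begin{proof}
Follow a uniformly random path with signs $x_t$. Let $\Delta_t$ and $\Delta'_t$ be the half-differences of $M$ and of $v$ along it, and write $\|\Delta\|^2=E\sum_t\Delta_t^2$. With $A=\kappa\sum_t|\Delta_t'|$ we have
\[
\phi+A=\cE[\phi]+\sum_t\Delta'_tx_t,\qquad\phi=M_{\rm root}+\sum_t\Delta_tx_t.
\]
Thus $\cE[\phi]=M_{\rm root}+EA$, and $\|\Delta'-\Delta\|^2=\operatorname{Var}A\le\kappa^2l\|\Delta'\|^2$. Since $\|\Delta\|\le1$, we get $\|\Delta'\|\le2$. Therefore $|EA-\kappa S(\phi)|\le\kappa\sqrt l\,\|\Delta'-\Delta\|\le2\kappa^2l$.
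\end{proof}

Put $m=D^2$. A \emph{block of type} $\sigma\in\{+,-\}$ is the following random function $\phi$ on the leaves of a tree of depth $2m$. Each vertex $w$ of depth $m$ receives a uniform phase $\beta_w$. Each vertex $w$ of depth $m,\dots,2m-1$ receives an angle $\alpha_w$ with law $\nu_\sigma$. All these variables are independent, and we set $\beta_{w\pm}=\beta_w\pm\alpha_w$. Given them, the leaf values $\phi(w)\in\{-1,1\}$ are independent, with means $\cos\beta_w$. Let $e_\sigma$ be the expectation of $\cE[\phi]$.

\begin{lemma}\label{block}
For large $k$ the following hold.
\begin{itemize}
\item[(a)] The values of $\phi$ at any $D$ leaves have the same joint law for both types.
\item[(b)] $e_+-e_-\ge2/k$.
\item[(c)] $P(|\cE[\phi]-e_\sigma|>0.9^m)\le2\exp(-1.125^m/2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Given the phases and angles, the probability of a prescribed pattern is a product of $D$ factors $(1\pm\cos\beta_w)/2$. This is a trigonometric polynomial of degree at most $D$ in each angle. Apply Lemma \ref{angles} to one angle at a time.

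(b) Let $w$ have depth $2m-j$, where $0\le j\le m$, and put $R_w=M_w-\lambda^j\cos\beta_w$. For $j\ge1$,
\[
R_w=\lambda^{j-1}\cos\beta_w\,(\cos\alpha_w-\lambda)+\tfrac12(R_{w+}+R_{w-}).
\]
By induction, $R_{w+}$ and $R_{w-}$ are centered and independent given $(\beta_w,\alpha_w)$, and $ER_w^2\le CD^{-3}+2^{-j}$. Further,
\[
\Delta_w=-\lambda^{j-1}\sin\beta_w\sin\alpha_w+\tfrac12(R_{w+}-R_{w-}),
\]
where $\beta_w$ is uniform and independent of $\alpha_w$. Hence
\[
E|\Delta_w|=\frac2\pi\lambda^{j-1}\int|\sin\alpha|\,d\nu_\sigma+O(D^{-3/2}+2^{-j/2}).
\]
If instead $w$ has depth $m-j$ with $j\ge1$, then $\Delta_w$ is an average of $2^j$ independent centered variables bounded by $1$. So $E|\Delta_w|\le2^{-j/2}$.

Since $\lambda^m\ge c$, summing over the depths shows that $ES(\phi)$ is larger for type $+$ than for type $-$, by at least $cD-C\sqrt D$. For both types $EM_{\rm root}=0$. We have $2m\kappa^2\le1/k$ and $\kappa D\ge(8k)^{-1/2}$. Lemma \ref{expand} now gives $e_+-e_-\ge ck^{-1/2}-4/k\ge2/k$ for large $k$.

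(c) The number $\cE[\phi]$ is a function of the $2^m$ independent values of $v$ at depth $m$, which lie in $[-1,1]$. By (\ref{rec}), changing one of them changes $\cE[\phi]$ by at most $2((1+\kappa)/2)^m\le2\cdot0.6^m$. Apply McDiarmid's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hard}]
We stack $k$ layers of blocks. Under $\mathbb P_\pm$ the first block has type $\pm$. Below each of its leaves we draw, independently, a block whose type is the value at that leaf, and so on. The function $\psi$ consists of the leaf values of the last layer.

Define $y_0^\pm=\pm1$ and
\[
y_{j+1}^\pm=\tfrac12(y_j^++y_j^-)+\tfrac12(y_j^+-y_j^-)e_\pm,\qquad y^\pm=y_k^\pm.
\]
By Lemma \ref{block}(b), $2k^{-j}\le y_j^+-y_j^-\le2$. In particular $y^+-y^-\ge2/D$.

There are at most $2^{2km}$ blocks. By Lemma \ref{block}(c), with probability at least $9/10$ each of them satisfies $|\cE[\phi]-e_\sigma|\le0.9^m$, where $\sigma$ is its type. On this event, consider a vertex of type $\sigma$ with $j$ layers below it. By induction on $j$, using the two properties of $\cE$ stated after (\ref{rec}), the value of $v$ there is within $j\,0.9^m$ of $y_j^\sigma$. Since $k\,0.9^m\le1/n$, this proves (i).

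For (ii), we show that in a stack of $j$ layers the law of fewer than $D^j$ values does not depend on the first type. For $j=0$ there is nothing to prove. Take fewer than $D^{j+1}$ leaves of a stack of $j+1$ layers. Call a leaf of the first block heavy if at least $D^j$ of the chosen leaves lie below it. There are fewer than $D$ heavy leaves. Given the first block, the substacks are independent, and by induction the law of the chosen values depends only on the types of the heavy leaves. By Lemma \ref{block}(a), the law of these types does not depend on the first type.
\end{proof}

\section{Path-dependent PDE}

We now come to the cost of solving (PDE).

\begin{theorem}\label{main}
Fix $d\ge1$ and $L\ge1$. There are constants $c,C>0$ such that, for all small $\eps$,
\[
\exp\Big(c\,\frac{\log^2(1/\eps)}{\log\log(1/\eps)}\Big)\le N(\eps)\le\exp\Big(C\,\frac{\log^2(1/\eps)}{\log\log(1/\eps)}\Big).
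\]
The lower bound holds even if it is known that $f=|z|$ and $g\equiv-\infty$, and only evaluations of $\Phi$ are counted.
\end{theorem}

\begin{proof}[Proof of the lower bound]
Take $k,D,n$ as in Proposition \ref{hard}, and let $\kappa$ be the probability that a standard Gaussian variable lies in $[-n^{-1/2},n^{-1/2}]$. Then $\frac12n^{-1/2}\le\kappa\le n^{-1/2}$. Let $\Delta_i\gamma$, $1\le i\le n$, be the increments of the first coordinate of $\gamma$ on the grid of step $1/n$. Let $x(\gamma)\in\{-1,1\}^n$ be the vector of their signs, with any convention at $0$. With $a=n^{-4}$, define
\[
\Phi_\psi(\gamma)=\psi(x(\gamma))\,\min\big(a,\tfrac12\min_i|\Delta_i\gamma|\big).
\]
The second factor is $1$-Lipschitz. If $x(\gamma)$ and $x(\gamma')$ differ in the $i$-th place, then
\[
|\Phi_\psi(\gamma)-\Phi_\psi(\gamma')|\le\tfrac12(|\Delta_i\gamma|+|\Delta_i\gamma'|)=\tfrac12|\Delta_i\gamma-\Delta_i\gamma'|\le\sup|\gamma-\gamma'|.
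\]
So $\Phi_\psi$ satisfies (\textbf{H1}). An evaluation of $\Phi_\psi$ reveals at most one value of $\psi$.

Let $f=|z|$, and use Lemma \ref{known}(c). On one step of the grid, the largest expectation of $\pm\operatorname{sign}(\Delta_iB)$ is attained by a constant drift, and equals $\kappa$. Hence the BSDE with terminal value $\psi(x(B))$ follows the recursion (\ref{rec}), and its initial value is $\cE[\psi]$. Next, $P(\min_i|\Delta_iB|<2a)\le2an^{3/2}$ and $E(dP^\theta/dP)^2\le e$. So this event has $P^\theta$-probability at most $1/n$, and the solution with terminal value $\Phi_\psi$ satisfies
\[
|u(0)-a\cE[\psi]|\le a/n.
\]
Therefore $|u(0)-ay^\pm|\le2a/n$ with $\mathbb P_\pm$-probability at least $9/10$. For large $k$, the distance between these two intervals is at least $a/D>2D^{-10}$.

Suppose an algorithm achieves accuracy $D^{-10}$ with fewer than $D^k$ evaluations. Fix its random numbers. The probability of a given sequence of questions and answers is then the probability that $\psi$ takes given values on a given set of fewer than $D^k$ points. By Proposition \ref{hard}(ii), the output has the same law under $\mathbb P_+$ and $\mathbb P_-$. But it falls in each of two disjoint sets with probability at least $3/4-1/10>1/2$, which is impossible.

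Thus $N(k^{-10k})\ge k^{k^2}$. Given $\eps$, take the largest $k$ with $k^{-10k}\ge\eps$. Then $k\log k\sim\frac1{10}\log(1/\eps)$ and $\log k\sim\log\log(1/\eps)$, and the bound follows.
\end{proof}

For the upper bound we first freeze the path on a grid, as in \cite{BLT}. Let $1/H$ be an integer and $B^H(t)=B(H\lfloor t/H\rfloor)$. Set $\xi_{1/H}=\Phi(B^H_1)$. Going backward, let $(Y,Z)$ solve on $[jH,(j+1)H]$ the BSDE without obstacle that has generator $f(B^H_{jH},\cdot,\cdot)$ and terminal value $\xi_{j+1}$. Put $\xi_j=\max(g(B^H_{jH}),Y(jH))$.

\begin{lemma}\label{coarse}
We have $|u(0)-\xi_0|\le C_L\sqrt d\,H^{1/4}$. Each $\xi_j$ is a function of the first $j$ increments of $B^H$. It is bounded by $C_L$ and $C_L$-Lipschitz in the last increment.
\end{lemma}

\begin{proof}
By comparison and backward induction, $\xi_j$ is given by the conditional form of Lemma \ref{known}(b), with the frozen data and with stopping times restricted to the grid. A change of the $j$-th increment shifts the whole later path by a constant. So the last two claims follow from Lemma \ref{known}(a), applied with $\tau=\tau'$.

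Let $w=\sup_{|s-t|\le H}|B(s)-B(t)|$. A fourth moment bound gives $Ew^2\le CdH^{1/2}$. Freezing changes the data by at most $L(w+H)$. For any stopping time $\tau$, let $\tau'$ be the first grid time in $[\tau,1]$. The payoff at $\tau$ exceeds the frozen payoff at $\tau'$ by at most $L(w+H)$; here we use $g\le\Phi$ on $\Lambda_1$. Lemma \ref{known}(a) now compares the two suprema in both directions.
\end{proof}

\begin{proof}[Proof of the upper bound]
Constants now depend on $d$ and $L$ only. Put
\[
H=1/\lceil\eps^{-5}\rceil,\qquad h=H^2,\qquad K=\Big\lceil\frac{3\log(1/\eps)}{\log\log(1/\eps)}\Big\rceil.
\]
By Lemma \ref{coarse} it suffices to compute $\xi_0$ within $\eps/2$. By Lemmas \ref{coarse} and \ref{zhang}, $|Y|+|Z|\le C$. So we may truncate $f$ at a constant without changing $\xi_0$, and assume that $f$ is bounded. We use a Picard iteration in which each iterate is a stopping problem.

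\smallskip\emph{Step 1: the fine grid.}
Let $t_i=ih$ and $n=1/h$. Write $E_i$ for conditioning on $\mathcal F_{t_i}$, and $f_i$ for the frozen generator on $[t_i,t_{i+1})$. If $t_i=jH$, put $y_i=\xi_j$ and $g_i=g(B^H_{jH})$. Otherwise put $y_i=Y(t_i)$ and $g_i=-\infty$. Then, for $i<n$,
\begin{equation}\label{scheme}
y_i=\max(g_i,\,E_iy_{i+1}+hF_i),\qquad F_i=h^{-1}E_i\int_{t_i}^{t_{i+1}}f_i(Y,Z)\,ds.
\end{equation}
For an adapted sequence $y$ define
\[
\Theta_i(y)=\big(E_iy_{i+1},\ h^{-1}E_i[y_{i+1}(B(t_{i+1})-B(t_i))]\big).
\]
Since $f$ and $Z$ are bounded, for $s\in(t_i,t_{i+1})$ the $L^2$ distance from $\Theta_i(y)$ to $(Y(s),\bar Z_i)$ is at most $C\sqrt h$. We apply Lemma \ref{zhang}, conditionally on the past, on each of the $1/H$ coarse intervals. This gives
\begin{equation}\label{consist}
\sum_ih\,E|F_i-f_i(\Theta_i(y))|^2\le Ch/H=CH.
\end{equation}

\emph{Step 2: the iteration.}
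We shall construct uniformly bounded adapted sequences $F^0=0,F^1,\dots,F^K$. Let $y^k$ solve the recursion in (\ref{scheme}) with $F^k$ in place of $F$, and with $y^k_n=y_n$. The construction will ensure that
\begin{equation}\label{inexact}
|F^{k+1}_i-f_i(\Theta_i(y^k))|\le H.
\end{equation}
Write $\delta y=y^k-y$, $\delta F=F^k-F$ and $\Theta_i(\delta y)=(a_i,z_i)$. Then $|\delta y_i|\le|a_i|+h|\delta F_i|$. By Bessel's inequality, $a_i^2+h|z_i|^2\le E_i\delta y_{i+1}^2$. Since $Kh\le1$,
\[
\delta y_i^2+h(a_i^2+|z_i|^2)\le(1+2Kh)E_i\delta y_{i+1}^2+\frac{2h}K\delta F_i^2.
\]
Define $\|F\|^2=\sum_i(1+2Kh)^ih\,E|F_i|^2$. Multiplying by the weights and summing, we get
\[
\delta y_0^2+\|\Theta(\delta y)\|^2\le\frac2K\|\delta F\|^2.
\]
With (\ref{consist}) and (\ref{inexact}), this gives $\|F^{k+1}-F\|^2\le\frac CK\|F^k-F\|^2+Ce^{2K}H$. Hence
\[
|y_0^K-\xi_0|^2\le Ce^{2K}\big((C/K)^K+H\big)\le\eps^{3-o(1)}.
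\]

\emph{Step 3: the algorithm.}
Suppose we can sample a variable $\hat F^k_i$, bounded by $\sup|f|$, whose conditional mean given the first $i$ fine increments is $F^k_i$. For $k=0$ we take $\hat F^0=0$. Consider the chain whose state records these increments and an accumulated reward. A step draws the next increment and, independently, adds a fresh sample of $h\hat F_i^k$ to the reward. The payoff is the reward plus $g_i$, or plus $y_n$ at the last date. The Snell envelope of this payoff is exactly the reward plus $y^k_i$.

The value $-\infty$ can be replaced by a constant so low that stopping there is never optimal. The payoff then lies in $[-C,C]$, uniformly in $k$. By Theorem \ref{stop} and a median, we can estimate $y^k_i$ at any state, with root mean square error $H^3$, using $H^{-C}$ steps of this chain.

To sample $\hat F^{k+1}_i$, draw $\lceil H^{-6}\rceil$ independent values of the next increment, and estimate $y^k_{i+1}$ at each of them. Form the empirical version of $\Theta_i(y^k)$, and apply $f_i$. We \emph{define} $F_i^{k+1}$ as the conditional mean of the result. The mean error is at most $CH^3/\sqrt h=CH^2$, so (\ref{inexact}) holds for small $\eps$.

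A step at level $k+1$ thus costs at most $H^{-C}$ times as much as a step at level $k$. So $y_0^K$ is computed within $\eps/4$, with probability at least $3/4$, at cost $H^{-C(K+1)}$. This is the stated bound.
\end{proof}

\begin{corollary}\label{amer}
Assume (\textbf{H1})--(\textbf{H3}), and let $f$ be independent of $(y,z)$. Then $u(0)$ can be computed within $\eps$, with probability at least $3/4$, at cost $C_L(d/\eps)^c$, where $c$ is an absolute constant.
\end{corollary}

\begin{proof}
In Lemma \ref{coarse} take $1/H$ of order $C_L\,d^2\eps^{-4}$. Then $\xi_0$ is the value of a stopping problem with horizon $1/H$, whose payoff can be taken in an interval of length $C_L$. Apply Theorem \ref{stop}.
\end{proof}

\begin{remark}
The lower bound uses the kink of $|z|$ at the origin, which is excluded by the smoothness assumptions of \cite{PW}. We do not determine the cost for smooth generators, nor for an obstacle problem whose generator depends on $y$ but not on $z$. In both cases the upper bound of Theorem \ref{main} applies.
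\end{remark}

\begin{example}
Let $\varphi$ and $\chi$ be bounded Lipschitz functions, and let
\[
g(\gamma_t)=\varphi\Big(\gamma(t),\ \int_0^t\chi(\gamma(s))ds,\ \sup_{s\le t}|\gamma(s)|\Big),\qquad\Phi=g|_{\Lambda_1}.
\]
For $f=0$, the number $u(0)$ is the price of an American option on $d$ assets with Asian and lookback features. By Corollary \ref{amer} it can be computed at a cost polynomial in $d$ and $1/\eps$. With finitely many exercise dates, Theorem \ref{stop} gives a polynomial number of simulation steps for any model and any bounded measurable payoff.

If the drift is uncertain, which corresponds to $f=|z|$, Theorem \ref{main} still gives a quasi-polynomial method in each fixed dimension. It also shows that no polynomial method can cover all Lipschitz payoffs of the path, even for European options on one asset.
\end{example}

\end{document}
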